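\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathbb R}
\newcommand{\tf}{\mathfrak t}
\newcommand{\eps}{\epsilon}
\newcommand{\td}{\widetilde}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Smooth dependence of Ricci flow through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
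We prove that the canonical Ricci flow through singularities on a closed $3$-manifold depends smoothly on its initial metric. Nothing is assumed about the number or the type of the singularities, which may appear, merge or disappear as the metric varies. The Taylor coefficients of the flow solve linear equations on the singular spacetime, and the $k$-th coefficient is bounded by a multiple of $(1+|R|)^k$.

We also show that the spectrum of Perelman's operator $-4\triangle+R$ varies smoothly, though in general not analytically, across singular times. In particular, his gradient flow identity for the $\lambda$-functional holds in the classical sense at singular times, whenever $\lambda$ is a simple eigenvalue.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Perelman expected that his Ricci flow with surgery would converge to a canonical flow through singularities \cite{P1,P2}. Kleiner and Lott \cite{KL} constructed such a flow from every closed Riemannian $3$-manifold. Bamler and Kleiner proved that it is unique and stable \cite{BK1}, and that continuous families of metrics evolve into continuous families of flows \cite{BK2}.

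Continuity is what the topological applications require. Linearization, perturbation theory and transversality require derivatives, and it is not evident that these exist past the first singular time. A neckpinch may form for some values of a parameter and not for nearby values, so that even the topology of the time-slices depends on the parameter. Moreover, the derivatives cannot be bounded: already the variation $-2\Ric$ produced by a time shift blows up at every singularity.

In this paper we show that the flow has derivatives of all orders. The singular flows starting from a smooth family of metrics are the fibers of a single smooth manifold, on which the metric is smooth in space, time and parameter together (Theorem~\ref{thm_smooth}). The derivatives are found by differentiating the Ricci--DeTurck equation formally, and polynomial growth is the only condition that has to be imposed at the singularities (Theorem~\ref{thm_exp}). We then use this expansion to show that the spectrum of $-4\triangle+R$ loses no regularity when the topology changes (Theorem~\ref{thm_spec}).

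The closest earlier result is the Strong Stability Theorem \cite[Theorem~1.7]{BK1}. It bounds the difference of two flows by their initial difference times a large power of the curvature, and it is our starting point. Our linear estimate is an inhomogeneous, scalar version of the semi-local maximum principle in \cite[Section~9]{BK1}. We follow the blow-up strategy used there, which rests on an inequality of Anderson and Chow \cite{AC}. Gromov--Hausdorff convergence of the time-slices of singular flows is studied by Li \cite{Li}, and the $\lambda$-functional of a fixed space with conical singularities by Dai and Wang \cite{DW}. For perturbation arguments across singular times in mean curvature flow, see Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS}.

Our results refine the theory of \cite{BK1} and depend on it; they do not supersede it. They also leave open the larger problem of flowing through singularities in dimension four, for which we refer to Bamler and Lai \cite{BL}.

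\subsection{Background and setup}
Let $M$ be a closed, connected, orientable $3$-manifold. A \emph{Ricci flow spacetime} $(\M,\tf,\partial_\tf,g)$ consists of a $4$-manifold, a submersion $\tf:\M\to[0,\infty)$ with $\partial\M=\tf^{-1}(0)$, a vector field with $\partial_\tf\tf=1$, and a metric $g$ on $\ker d\tf$ with $\mathcal L_{\partial_\tf}g=-2\Ric$. Its time-slices are $\M_t=\tf^{-1}(t)$. For a metric $g_0$ on $M$, the \emph{singular Ricci flow} starting from $g_0$ is the unique spacetime with $\M_0=(M,g_0)$ given by \cite[Corollary~1.4]{BK1}. Singular points do not belong to $\M$, so its time-slices may be noncompact, disconnected or empty.

We measure scale by the smooth function
\[ \rho=(1+|{\Rm}|^2)^{-1/4}\in(0,1]. \]
For a tensor field $u$ on $\ker d\tf$ we use the pointwise norms
\[ |u|_m=\sum_{i+2j\le m}\rho^{i+2j}\,|\nabla^i\nabla_{\partial_\tf}^j u|, \]
where $\nabla_{\partial_\tf}$ is the time derivative given by Uhlenbeck's trick. We say that $u$ has \emph{order $p$} on $\M_{[0,T]}$ if $\rho^p|u|_m$ is bounded there for every $m$, and that it is \emph{tempered} if it has some finite order.

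Suppose that $\phi$ is a time-preserving embedding of an open subset of $\M$ into another spacetime $\M'$, whose inverse evolves by harmonic map heat flow. Then $h=\phi^*g'-g$ solves the Ricci--DeTurck perturbation equation \cite[Appendix~A]{BK1}
\begin{equation}\label{eq_RdT}
Lh:=\nabla_{\partial_\tf}h-\triangle h-2\Rm(h)=\Q[h],
\end{equation}
where
\begin{equation}\label{eq_Q}
\Q[h]=A_1(h)*h*\nabla^2h+A_2(h)*\nabla h*\nabla h+A_3(h)*\Rm*h*h
\end{equation}
and the $A_i$ are smooth for $|h|<1$. In addition,
\begin{equation}\label{eq_dt}
\phi^*\partial_{\tf'}=\partial_\tf+X(h),
\end{equation}
where the DeTurck vector field $X(h)$ is a smooth function of $h$ and $\nabla h$ with $X(0)=0$. We write $\Q_k(h_1,\dots,h_{k-1})$ for the coefficient of $s^k$ in the formal series $\Q[\sum_{j\ge1}s^jh_j]$. Thus $\Q_1=0$.

\subsection{Statement of the main results}
Let $(g_0^s)_{s\in S}$ be a smooth family of metrics on $M$, parameterized by a manifold $S$, and let $(\M^s,\tf^s,\partial_\tf^s,g^s)$ be the singular Ricci flow starting from $g^s_0$.

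\begin{theorem}[Smooth dependence]\label{thm_smooth}
The set $\mathbf M=\bigsqcup_{s\in S}\M^s$ has a unique structure of a smooth manifold with boundary such that:
\begin{enumerate}[label=(\alph*)]
\item The projection $\mathbf M\to S$ is a submersion, and it induces the given smooth structure on each fiber.
\item The boundary is $M\times S$, with its product structure.
\item The fiberwise objects $\tf^s$, $\partial^s_\tf$ and $g^s$ are smooth on $\mathbf M$.
\end{enumerate}
\end{theorem}

By Ehresmann's theorem we obtain the following statement, which does not mention spacetimes. Note that arbitrary singularities may occur before time $T$.

\begin{corollary}
Let $N$ be a compact component of $\M^{s_0}_T$. Then there is a smooth family of metrics $g^s_N$ on $N$, defined for $s$ near $s_0$ and equal to the given metric at $s_0$, such that $(N,g_N^s)$ is isometric to a component of $\M^s_T$.
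\end{corollary}

The next theorem identifies the derivatives.

\begin{theorem}[Expansion to all orders]\label{thm_exp}
There is a universal constant $\theta>0$ with the following property. Let $S$ be an open interval containing $0$, and let $T<\infty$. There are unique tempered fields $h_1,h_2,\dots$ on $\M^0_{[0,T]}$ with
\begin{equation}\label{eq_hier}
Lh_k=\Q_k(h_1,\dots,h_{k-1}),\qquad h_k|_{\M^0_0}=\tfrac1{k!}\,\partial_s^kg^s_0\big|_{s=0}.
\end{equation}
They satisfy:
\begin{enumerate}[label=(\alph*)]
\item $h_k$ has order $2k$. In particular, $|h_k|\le C_k(1+|R|)^k$.
\item For small $s\ne0$ there is a time-preserving embedding $\phi_s$ of $\{\rho>|s|^\theta\}\subset\M^0_{[0,T]}$ into $\M^s$, equal to the identity at time $0$, such that for all $N,m\ge0$
\[ \Big|\phi_s^*g^s-g^0-\sum_{k=1}^Ns^kh_k\Big|_m\le C_{N,m}\big(|s|\rho^{-2}\big)^{N+1}. \]
\end{enumerate}
\end{theorem}

So the expansion parameter is $s$ times the curvature. No smaller power of the curvature would do: for shrinking round spheres of varying initial radius, $h_1$ is a constant multiple of $Rg$.

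Lastly, consider the Friedrichs extension of $-4\triangle+R$ on $C_c^\infty(\M^s_t)$. Since $R$ is proper and bounded below, its spectrum consists of eigenvalues $\lambda_1(s,t)\le\lambda_2(s,t)\le\cdots$ of finite multiplicity. We set $\lambda_i=\infty$ if the time-slice is empty.

\begin{theorem}[Smoothness of the spectrum]\label{thm_spec}
Let $t_0>0$ and suppose that $\Lambda\in\R$ is not an eigenvalue at $(s_0,t_0)$. Then near $(s_0,t_0)$ the polynomial
\[ \prod_{\lambda_i(s,t)<\Lambda}\big(z-\lambda_i(s,t)\big) \]
has constant degree, and its coefficients are smooth functions of $(s,t)$. In particular, simple eigenvalues are smooth.
\end{theorem}

\begin{corollary}\label{cor_lambda}
In a singular Ricci flow, let $t>0$ be a time, singular or not, at which $\lambda_1$ is simple; for example, a time at which $\M_t$ is nonempty and connected. Let $e^{-f/2}$ be the normalized first eigenfunction, on the component that supports it. Then $\lambda_1$ is smooth near $t$, and
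\[ \frac{d\lambda_1}{dt}=2\int|{\Ric}+\nabla^2f|^2e^{-f}\,d\vol. \]
\end{corollary}

In Theorem~\ref{thm_spec}, smoothness cannot be improved to analyticity; see Example~\ref{ex}.

\subsection{A brief sketch of the proof}
The comparison maps of \cite{BK1} between $\M^0$ and $\M^s$ are defined down to a scale that is a fixed power of $|s|$. We cut off the associated perturbation at such a scale. The error is not small in absolute terms. However, where it is supported, every power of $|s|$ can be traded for a power of the curvature. So the error vanishes to infinite order in $s$ in the sense of tempered fields.

The linearized equation obeys an a priori estimate for every sufficiently large polynomial weight, with no boundary condition at the singularities. Using a larger weight at each step, we extract the Taylor coefficients one at a time. They solve exact equations, from which we recover their true growth.

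This gives an expansion at each parameter value, in a gauge that depends on that value. To remove the gauge we use charts defined by developing paths from the initial time-slice. In these charts the expansions become ordinary Taylor expansions with uniform remainders, and smoothness follows.

\section{Organization of the paper}
Sections~\ref{sec_conv} and \ref{sec_prelim} contain conventions and the results that we quote. Section~\ref{sec_lin} proves the linear estimate. Theorems~\ref{thm_exp}, \ref{thm_smooth} and \ref{thm_spec} are proven, in this order, in Sections~\ref{sec_exp}, \ref{sec_smooth} and \ref{sec_spec}. The appendix contains a short proof of the Anderson--Chow inequality.

\section{Conventions}\label{sec_conv}
All our statements are local in the parameter. We therefore fix $T<\infty$ and a set $\mathcal G$ of initial metrics that is compact in the smooth topology, and we restrict all flows to $[0,T]$. Constants $c,C$ may depend on $\mathcal G$, on $T$, on bounds for the $s$-derivatives of the family $g^s_0$, and on indices such as $p,m,N$. They do not depend on the individual flow. This uniformity will allow us to move the base point of an expansion.

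We write $\Box=\partial_\tf-\triangle$, and $P(x,r)$ for the backward parabolic ball of radius $r$, truncated at time $0$. It is \emph{unscathed} if it is a relatively compact product domain.

\section{Preliminaries}\label{sec_prelim}

\subsection{Geometry of singular Ricci flows}
The following facts hold for the singular Ricci flows with initial metric in $\mathcal G$. See \cite[Theorem~1.3, Section~5]{KL} and \cite[Subsection~8.1, Lemma~13.2]{BK1}; the normalizations used there can be arranged by one fixed rescaling.

\begin{lemma}\label{lem_geom}
\begin{enumerate}[label=(\alph*)]
\item We have $R\ge-C$, $|{\Rm}|\le C(1+R_+)$ and $\vol\M_t\le C$. The sets $\{\rho\ge r\}$, $r>0$, are compact.
\item Each $P(x,c\rho(x))$ is unscathed, and $\frac12\rho(x)\le\rho\le2\rho(x)$ on it. The injectivity radius at $x$ is at least $c\rho(x)$, and $|{\Rm}|_m\le C_m\rho^{-2}$.
\item If $x_i$ are points in a sequence of such flows and $\rho(x_i)\to0$, then the flows, parabolically rescaled by $\rho(x_i)^{-1}$, subconverge smoothly on backward parabolic neighborhoods of $x_i$ to a $\kappa$-solution.
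\item Each $x$ can be joined to $\M_0$ by a path in $\M_{[0,\tf(x)]}$ along which $\rho\ge c\rho(x)$.
\end{enumerate}
\end{lemma}

Recall that a $\kappa$-solution is a complete, noncollapsed ancient flow with bounded nonnegative sectional curvature and $R>0$. By (b), $|\rho^b|_m\le C\rho^b$ for every $b\in\R$.

\subsection{The stability estimate}

\begin{lemma}[Bamler--Kleiner]\label{lem_BK}
There is a universal $E\ge1$ with the following property. Let $g_0,g_0'\in\mathcal G$ satisfy $|g_0'-g_0|\le\delta\le c$, with flows $\M,\M'$. Then there is a time-preserving embedding $\phi$ of a neighborhood of $\{\rho\ge C\delta^{1/(2E)}\}\subset\M$ into $\M'$ that is the identity at time $0$, such that $h=\phi^*g'-g$ satisfies \eqref{eq_RdT}, \eqref{eq_dt} and
\[ |h|\le C\delta\rho^{-2E}. \]
\end{lemma}

\begin{proof}
After a fixed rescaling, both flows satisfy the canonical neighborhood assumption of \cite[Theorem~1.7]{BK1} at scales $(0,1)$. That theorem provides $E$ and $\eps>0$ such that, for $0<r\le1$, an initial difference of at most $\eps r^{2E}$ yields a comparison map on a domain containing $\{|{\Rm}|<r^{-2}\}$ with $|h|\le r^{2E}(|{\Rm}|+1)^E$. Its inverse evolves by harmonic map heat flow \cite[Definition~7.2]{BK1}. Take $r=(\delta/\eps)^{1/(2E)}$.
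\end{proof}

\subsection{A criterion for smoothness}

\begin{lemma}\label{lem_taylor}
\begin{enumerate}[label=(\alph*)]
\item Let $F$ be continuous on an open interval $I$. Suppose that for every $N$ there are $c_N,C_N>0$, and for every $s_1\in I$ a polynomial $p$ of degree at most $N$, such that $|F(s)-p(s)|\le C_N|s-s_1|^{N+1}$ whenever $|s-s_1|\le c_N$. Then $F$ is smooth.
\item A function on a manifold is smooth if its composition with every smooth curve is smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), difference quotients of order $N+1$ annihilate $p$, so those of $F$ are uniformly bounded. Hence the distribution $F^{(N+1)}$ is a bounded function. Part (b) is Boman's theorem \cite{Bo}.
\end{proof}

\section{The linear estimate}\label{sec_lin}
Choose a constant $a>0$ with $R+a\ge1$. By Lemma~\ref{lem_geom}(a), $R+a$ is comparable to $\rho^{-2}$. Lemma~\ref{lem_AC} therefore gives a constant $C_0$ such that, for every symmetric $2$-tensor $h$,
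\begin{equation}\label{eq_V}
2\Rm(h,h)\le V|h|^2,\qquad\text{where}\quad V:=\frac{2|{\Ric}|^2}{R+a}+C_0.
\end{equation}
Since $\Box R=2|{\Ric}|^2$, the function $W=e^{C_0\tf}(R+a)$ satisfies $\Box W=VW$.

Differential inequalities are understood in the viscosity sense, with test functions on backward neighborhoods, so that the final time is included. A continuous function $u\ge0$ satisfies $\Box u\le Vu+F$, with $F\geq 0$, as soon as it does so classically on $\{u>0\}$. By Kato's inequality and \eqref{eq_V}, this applies to $u=|h|$ and $F=|Lh|$. We will use the strong maximum principle, and the fact that the upper relaxed limit of a locally bounded sequence of subsolutions is a subsolution of the limiting equation \cite[Section~6]{CIL}.

The first lemma is a scalar form of the Vanishing Theorem \cite[Theorem~9.8]{BK1}.

\begin{lemma}\label{lem_liouville}
Let $v\ge0$ be upper semicontinuous on a $\kappa$-solution, and suppose that $\Box v\le2|{\Ric}|^2R^{-1}v$ and $v\le CR^{1+\chi}$ for some $\chi>0$. Then $v=0$.
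\end{lemma}

\begin{proof}
The number $A=\sup v/R$ is finite, because $R$ is bounded. Suppose that $A>0$. Along a maximizing sequence, $R$ is bounded below by a positive constant. Pass to a pointed limit of the flow along this sequence, and to the upper relaxed limit of $v$. On the limiting $\kappa$-solution we obtain a subsolution with $v\le CR^{1+\chi}$ and $v\le AR$, where equality holds in the latter at the base point.

Then $AR-v$ is a nonnegative supersolution of the heat equation with a zero, so it vanishes at all earlier times. Hence $R^\chi\ge A/C$ at those times. This is impossible on an ancient flow of bounded curvature, since $\Box R\ge\frac23R^2$.
\end{proof}

\begin{proposition}\label{prop_lin}
Let $p>2$. Suppose that $u\ge0$ is continuous on $\M$, that $\rho^qu$ is bounded for some $q$, and that $\Box u\le Vu+F$ with $F\ge0$. Then
\[ \sup_\M\rho^pu\le C_p\Big(\sup_{\M_0}u+\sup_\M\rho^{p+2}F\Big). \]
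\end{proposition}

\begin{proof}
We may assume that $q\ge p$. For $H>0$ and $\delta\in[0,1]$ set
\[ \omega=e^{H\tf}(\rho^{-p}+\delta\rho^{-q}). \]

\begin{claim}
There are $H$ and $C$, depending on $p,q$ but not on $\delta$, such that whenever $u/\omega$ is bounded,
\[ \sup\frac u\omega\le C\Big(\sup_{\M_0}u+\sup\frac{\rho^2F}\omega\Big). \]
\end{claim}

Assuming the claim, let $\delta\searrow0$ to see that $\rho^pu$ is bounded if the right-hand side of the proposition is finite. The claim for $q=p$ then proves the proposition.

Suppose that the claim fails. Then there are flows, numbers $H_i\to\infty$ and $\delta_i$, and functions $u_i,F_i$ with
\[ \sup\frac{u_i}{\omega_i}=1,\qquad \sup_{\M_0}u_i\to0,\qquad\sup\frac{\rho^2F_i}{\omega_i}\to0. \]
Choose $x_i$ with $u_i(x_i)\ge\frac12\omega_i(x_i)$, and put $r_i=\rho(x_i)$ and $v_i=u_i/\omega_i(x_i)$. Rescale parabolically by $r_i^{-1}$, and let $\tau\le0$ be the rescaled time, measured from $x_i$. Then $v_i(x_i)\ge\frac12$ and
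\begin{equation}\label{eq_vi}
v_i\le e^{H_ir_i^2\tau}\max\big\{(r_i/\rho)^p,(r_i/\rho)^q\big\},\qquad \Box v_i\le r_i^2Vv_i+o(1),
\end{equation}
where the error is uniform on regions on which $r_i/\rho$ is bounded. Also, $v_i\to0$ uniformly on the initial time-slices. After passing to a subsequence we are in one of two cases.

\emph{Case 1: $r_i$ is bounded below by a positive constant.}
On the parabolic ball of Lemma~\ref{lem_geom}(b), both $v_i$ and $\Box v_i$ are bounded above by a constant $C_1$. Let $\eta\ge0$ be a time-independent function on this ball with bounded Laplacian, which vanishes at $x_i$ and equals $1$ near the lateral boundary. Fix a small $\alpha>0$ and let $\alpha_i=\min\{\alpha,r_i^{-2}\tf(x_i)\}$. On the part of the ball where $\tau\ge-\alpha_i$, the maximum principle gives
\[ v_i\le\sup_{\tau=-\alpha_i}v_i+C_1\eta+C_2(\tau+\alpha_i). \]
The first term tends to zero, either by \eqref{eq_vi} or because the supremum is taken in the initial time-slice. Evaluating at $x_i$ gives $\frac12\le C_2\alpha$, which is false for small $\alpha$.

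\emph{Case 2: $r_i\to0$.}
By Lemma~\ref{lem_geom}(c), the rescaled flows subconverge to a $\kappa$-solution. On it, $r_i/\rho\to|{\Rm}|^{1/2}$ and $r_i^2V\to2|{\Ric}|^2/R$. Since its curvature is bounded, \eqref{eq_vi} shows that the upper relaxed limit $v$ of the $v_i$ satisfies $v\le CR^{p/2}$. As $p>2$, Lemma~\ref{lem_liouville} gives $v=0$. But $v\ge\frac12$ at the base point.
\end{proof}

\begin{corollary}\label{cor_lin}
Let $h$ be a tempered symmetric $2$-tensor field on $\M$.
\begin{enumerate}[label=(\alph*)]
\item For $p>2$ and $m\ge0$,
\[ \sup\rho^p|h|_m\le C\Big(\|h\|_{C^{m+2}(\M_0)}+\sup\rho^{p+2}|Lh|_{m+2}\Big). \]
In particular, $h$ is determined by $Lh$ and $h|_{\M_0}$.
\item If $Lh=0$, then $|h|\le W\sup_{\M_0}(|h|/W)$, and $h$ has order $2$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a) with $m=0$, apply Proposition~\ref{prop_lin} to $u=|h|$. For (b), let $A=\sup_{\M_0}|h|/W$ and apply it to $u=(|h|-AW)_+$ with $F=0$. In both cases the higher derivatives are bounded by the local estimates for linear parabolic systems on the balls of Lemma~\ref{lem_geom}(b), using the initial data if the ball meets $\M_0$.
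\end{proof}

\section{The expansion}\label{sec_exp}

\begin{proof}[Proof of Theorem~\ref{thm_exp}]
Write $\M=\M^0$ and $g=g^0$. For small $s\ne0$, let $\phi_s$ and $h^s=\phi_s^*g^s-g$ be given by Lemma~\ref{lem_BK} with $\delta=C|s|$. We assume no regularity of these maps in $s$. Set
\[ \beta=4E,\qquad\sigma=|s|\rho^{-\beta}. \]
For a family of tensor fields $u^s$ on $\M$, write $u^s=O(\sigma^N)$ if $|u^s|_m\le C_m\sigma^N$ on all of $\M$ for every $m$.

\emph{Step 1: Truncation.}
For small $s$, the map $\phi_s$ is defined on all parabolic balls $P(x,c\rho(x))$ with $\sigma(x)\le2$, and $|h^s|\le C|s|^{1/2}$ on them. The local derivative estimates for \eqref{eq_RdT} (see \cite[Lemma~A.14]{BK1}) give
\begin{equation}\label{eq_hs}
|h^s|_m\le C_m|s|\rho^{-2E}\le C_m\min\{\sigma,2|s|^{1/2}\}\qquad\text{on }\{\sigma\le2\}.
\end{equation}
Here we have used that $g^s_0-g^0_0=O(|s|)$ in every $C^m$-norm.

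Let $\chi$ be a cutoff function with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and put $\td h^s=\chi(\sigma)h^s$. This field is defined on all of $\M$, and $\td h^s=O(\sigma)$. The field $\rho^2(L\td h^s-\Q[\td h^s])$ is bounded in every norm $|\cdot|_m$, and it is supported in $\{1\le\sigma\le2\}$. Therefore
\begin{equation}\label{eq_err}
L\td h^s-\Q[\td h^s]=\rho^{-2}O(\sigma^N)\qquad\text{for every }N.
\end{equation}

\emph{Step 2: Construction of the coefficients.}
We prove by induction on $N\ge1$ that there are solutions $h_k$ of \eqref{eq_hier} of order $\beta k$, for $k<N$, such that
\begin{equation}\label{eq_ind}
w^s_N:=\td h^s-\sum_{k<N}s^kh_k=O(\sigma^N).
\end{equation}
The case $N=1$ is Step 1. Assume the statement for $N$. We first check that
\begin{equation}\label{eq_Qexp}
\Q[\td h^s]-\sum_{k\le N}s^k\Q_k=\rho^{-2}O(\sigma^{N+1}).
\end{equation}
On $\{\sigma\le2\}$, expand the functions $A_i(\td h^s)$ in \eqref{eq_Q} to degree $N$, which is legitimate by \eqref{eq_hs}, and insert \eqref{eq_ind}. Since $\Q$ is at least quadratic, every term containing $w^s_N$ has a further factor $O(\sigma)$. On $\{\sigma\ge2\}$ we have $\Q[\td h^s]=0$, while $\rho^2s^k\Q_k=O(\sigma^k)$ and $\sigma^k\le\sigma^{N+1}$. This proves \eqref{eq_Qexp}.

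Combining \eqref{eq_hier}, \eqref{eq_err} and \eqref{eq_Qexp}, we get
\[ Lw^s_N=s^N\Q_N+\rho^{-2}O(\sigma^{N+1}). \]
The fields $s^{-N}w^s_N$ have order $\beta N$, uniformly in $s$. So along some sequence $s\to0$ they converge locally smoothly to a field $h_N$ of order $\beta N$, which solves \eqref{eq_hier}. Now, for \emph{every} small $s$, the tempered field $w^s_{N+1}=w^s_N-s^Nh_N$ satisfies
\[ Lw^s_{N+1}=\rho^{-2}O(\sigma^{N+1}),\qquad\|w^s_{N+1}\|_{C^m(\M_0)}\le C_m|s|^{N+1}. \]
Corollary~\ref{cor_lin}(a) with $p=\beta(N+1)$ gives $w^s_{N+1}=O(\sigma^{N+1})$, which completes the induction. The same corollary shows, by induction on $k$, that tempered solutions of \eqref{eq_hier} are unique.

\emph{Step 3: Improvement of the weights.}
By Corollary~\ref{cor_lin}(b), $h_1$ has order $2$. Let $k\ge2$, and suppose that $h_j$ has order $2j$ for $j<k$. By \eqref{eq_Q}, $\Q_k$ has order $2k+2$. Corollary~\ref{cor_lin}(a) with $p=2k$ shows that $h_k$ has order $2k$. This proves (a).

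Let $\theta=1/(2\beta)$. On $\{\rho>|s|^\theta\}$ we have $\sigma<|s|^{1/2}$, so $\td h^s=h^s$, and also $|s|\rho^{-2}\le1$. There, \eqref{eq_ind} with $2N+2$ in place of $N$ gives
\[ \Big|h^s-\sum_{k\le N}s^kh_k\Big|_m\le C\sum_{k=N+1}^{2N+1}(|s|\rho^{-2})^k+C|s|^{N+1}\le C(|s|\rho^{-2})^{N+1}. \]
This proves (b).
\end{proof}

All constants in this proof are uniform in the sense of Section~\ref{sec_conv}. So the base point $0$ may be replaced by any $s_1$ in a compact subinterval of $S$, with constants independent of $s_1$.

\section{The smooth structure}\label{sec_smooth}

\subsection{Charts by development}
Consider a spacetime $(\M,\tf,\partial_\tf,g)$, not necessarily satisfying the Ricci flow equation. The orthonormal frame bundle of $\ker d\tf$ carries four canonical vector fields. The fields $Z_1,Z_2,Z_3$ are the standard horizontal fields of the Levi-Civita connections of the time-slices. The field $Z_0$ is the lift of $\partial_\tf$ along which frames evolve by $\partial_te=-\frac12g^{-1}(\mathcal L_{\partial_\tf}g)e$. For $v\in\R^4$, let $\Theta_v$ be the time-one flow of $\sum v^iZ_i$, where it is defined.

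Fix a basis of one tangent space of $M=\M_0$, and let $e$ be its Gram--Schmidt orthonormalization. A \emph{word} is a finite sequence $w=(v_1,\dots,v_l)$ in $\R^4$ in which $v_1$ is a positive multiple of $(1,0,0,0)$. Define
\[ \Psi_w(v)=\text{the base point of }\Theta_v\Theta_{v_l}\cdots\Theta_{v_1}(e), \]
provided that the developed path exists and does not return to $\M_0$. If $\Psi_w(0)$ is defined, then $\Psi_w$ is a diffeomorphism near $0$.

In a singular Ricci flow, every point of positive time is of the form $\Psi_w(0)$. Indeed, call two such points equivalent if one is reached from the other by finitely many flows $\Theta_v$. This does not depend on the initial frame, and the equivalence classes are open. Since $\{\tf>0\}$ is connected by Lemma~\ref{lem_geom}(d), there is only one class.

\subsection{Proof of Theorem~\ref{thm_smooth}}
Let $\Psi^s_w$ denote these maps for $\M^s$.

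\emph{Step 1: The atlas.}
Fix $s_0\in S$. Let $\phi_s$ be the maps from $\M^{s_0}$ to $\M^s$ given by Lemma~\ref{lem_BK}, with $T$ larger than all times involved. By \eqref{eq_dt} and the derivative estimate \eqref{eq_hs}, the pulled-back structures $(\phi_s^*\partial_\tf^s,\phi_s^*g^s)$ converge locally smoothly to that of $\M^{s_0}$ as $s\to s_0$. Development commutes with pullback. Hence, if $\Psi^{s_0}_w(v_0)$ is defined, then $\Psi_w^s(v)$ is defined for $(s,v)$ near $(s_0,v_0)$, and
\begin{equation}\label{eq_conv}
\phi_s^{-1}\circ\Psi^s_w\longrightarrow\Psi^{s_0}_w\qquad\text{smoothly near }v_0.
\end{equation}

In particular, if $\Psi^{s_0}_w(0)$ is defined, there are a neighborhood $U$ of $s_0$ and a ball $B\subset\R^4$ about $0$ such that $\Psi_w^s$ embeds $B$ for every $s\in U$. We take the maps $(s,v)\mapsto\Psi^s_w(v)$ on $U\times B$ as charts of $\mathbf M\cap\{\tf>0\}$.

Apply \eqref{eq_conv} at an arbitrary parameter value in the overlap of two charts. By the inverse function theorem, the transition map has an open domain and is continuous. Similarly, distinct points of one fiber have disjoint neighborhoods, so the resulting topology is Hausdorff. It is second countable, because $\mathbf M\cap\{\tf>0\}$ is covered by the images of the open subsets of $S\times\R^4$ on which the maps $\Psi_w^s$, for rational words $w$, are defined and nondegenerate.

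\emph{Step 2: Smoothness.}
Let $F(s,v)$ be a component of a transition map, or of $\tf^s$, $\partial^s_\tf$ or $g^s$ in a chart. By Step 1, $F$ is continuous. By Lemma~\ref{lem_taylor}(b), it suffices to show that $F$ is smooth along smooth curves. After pulling back the family along such a curve, we may assume that $S$ is an interval, and consider $F(s,v(s))$ for a smooth function $v$.

Restrict to a small compact interval $I\subset S$. By Step 1, for $s\in I$ the developed paths that enter the definition of $F$ lie in $\{\rho\ge c\}$, and the differentials of the relevant charts have uniformly bounded inverses.

Fix $s_1\in I$ and $N$, and apply Theorem~\ref{thm_exp} with base point $s_1$. For $s$ near $s_1$, the number $F(s,v(s))$ can be computed inside $\M^{s_1}$, from the structure
\[ \big(\partial_\tf+X(h^s),\ g+h^s\big). \]
The computation consists of solving finitely many ordinary differential equations and their linearizations and, for a transition map, inverting a local diffeomorphism. All of this takes place in a region of uniformly bounded geometry.

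Let $F_N(s)$ be the result of the same computation with $h^s$ replaced by $\sum_{k\le N}(s-s_1)^kh_k$. Then $F_N$ is smooth on an interval of uniform size about $s_1$, with uniform bounds on its derivatives. By Theorem~\ref{thm_exp}(b), and the Lipschitz dependence of solutions of ordinary differential equations on their coefficients,
\[ |F(s,v(s))-F_N(s)|\le C|s-s_1|^{N+1}. \]
We may replace $F_N$ here by its Taylor polynomial of degree $N$ at $s_1$. The constants do not depend on $s_1$, so Lemma~\ref{lem_taylor}(a) shows that $F(s,v(s))$ is smooth.

\emph{Step 3: The boundary and uniqueness.}
Locally in $s$, all the flows are classical Ricci flows on a fixed domain $M\times[0,\tau)$, and these depend smoothly on $s$. We use the product structure there. It is compatible with the development charts whose paths stay in $\{\tf<\tau\}$, and hence, by Step 2, with the whole atlas. Assertions (a)--(c) now hold by construction.

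For any other smooth structure satisfying (a)--(c), the fields $Z_i$ and the initial frame $e$ are smooth in $s$. So our charts are local diffeomorphisms for that structure, as is the flow of $\partial_\tf$ from the boundary. Hence the two structures agree. \qed

\section{The spectrum of Perelman's operator}\label{sec_spec}
For a metric $g$, write $\mathcal H_g=-4\triangle_g+R_g$. We first show that eigenfunctions decay at the singularities faster than any power of the scale. This will compensate for the growth of the $h_k$. In this section, $|\cdot|_m$ involves spatial derivatives only.

\begin{lemma}\label{lem_decay}
For all $p\geq 2$ and $\Lambda<\infty$ there are $\eps>0$ and $C<\infty$ such that the following holds. Let $h$ be a smooth symmetric $2$-tensor field on a time-slice $\M_t$ with $|h|_3\le\eps$, and let $z\in\mathbb C$, $|z|\le\Lambda$. If $u\in L^2$ is smooth and $(\mathcal H_{g+h}-z)u=F$, then
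\[ \sup\rho^{-p}|u|\le C\big(\|u\|_{L^2}+\sup\rho^{2-p}|F|\big). \]
\end{lemma}

\begin{proof}
We may assume that the right-hand side is finite. Local elliptic estimates and Lemma~\ref{lem_geom}(b) show that $\rho^{3/2}|u|$ is bounded. So it suffices to prove the estimate with $\sup|u|/\omega$ on the left, where $\omega=\rho^p+\delta\rho^{-2}$, uniformly in $\delta\in(0,1]$.

If this fails, there is a sequence with $\eps_i\to0$ and $\sup|u_i|/\omega_i=1$, along which the right-hand side tends to zero. Choose $x_i$ with $|u_i(x_i)|\ge\frac12\omega_i(x_i)$. By the local estimates, $\rho(x_i)\to0$. After rescaling, a subsequence of $u_i/\omega_i(x_i)$ converges to a nonzero function $u$ on a time-slice of a $\kappa$-solution, with
\[ -4\triangle u+Ru=0,\qquad|u|\le C(R^{-p/2}+R). \]
Testing the equation with $\eta^2\overline u$, for a compactly supported $\eta$, gives
\[ \int R|u|^2\eta^2\le4\int|u|^2|\nabla\eta|^2. \]
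If the time-slice is compact, then $u=0$. Otherwise, by Brendle's classification \cite{Br}, it is a round cylinder, a quotient of one, or a Bryant soliton. In each case $R\ge c(1+d)^{-1}$, where $d$ is the distance to the base point. So $u$ grows polynomially, while
\[ \int_{B_r}|u|^2\le\frac Cr\int_{B_{2r}}|u|^2\qquad\text{for }r\ge1. \]
Iterating this inequality gives $u=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_spec}]
Choose a small $\tau>0$. For $(s,t)$ near $(s_0,t_0)$, the time-slices $\M^s_{\tau+t-t_0}$ form a smooth family of metrics on $M$. By uniqueness, the flows starting from these metrics have time-$(t_0-\tau)$ slice $\M^s_t$. So we may absorb $t$ into the parameter and work at a fixed time. Write $\mathcal H_s$ for the operator on $\M^s_t$, and let $n$ be the number of eigenvalues of $\mathcal H_{s_0}$ below $\Lambda$.

Fix a base point $s_1$ near $s_0$, and put $\delta=|s-s_1|$ in local coordinates on $S$. Let $\td h^s$ be the truncated perturbation on $\M^{s_1}$ from Step 1 of Section~\ref{sec_exp}, whose construction does not require $\dim S=1$. Let $\td{\mathcal H}_s$ be the operator of the metric $g+\td h^s$ on $\M^{s_1}_t$.

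\emph{Step 1: Truncation does not affect the eigenvalues to any finite order.}
We claim that for $i\le n+1$ and every $N$,
\begin{equation}\label{eq_ev}
\big|\min\{\lambda_i(\mathcal H_s),\Lambda+1\}-\min\{\lambda_i(\td{\mathcal H}_s),\Lambda+1\}\big|\le C_N\delta^N.
\end{equation}
On $\Omega=\{\rho\ge\delta^{1/\beta}\}\subset\M^{s_1}$, the map $\phi_s$ is an isometry from $g+\td h^s$ to $g^s$. The compact set $\phi_s(\Omega)$ contains $\M^s_0$, and by \eqref{eq_hs} the scale of $\M^s$ is at most $2\delta^{1/\beta}$ on its frontier. By Lemma~\ref{lem_geom}(d), it therefore contains $\{\rho\ge C\delta^{1/\beta}\}\subset\M^s$.

Take a normalized eigenfunction of either operator with eigenvalue at most $\Lambda+1$, and cut it off at a scale comparable to $\delta^{1/\beta}$, so that it is supported in the common region. By Lemma~\ref{lem_decay}, local derivative estimates and the volume bound, this changes the function by $O(\delta^N)$ in the form norm, for every $N$. The min-max principle, applied in both directions, gives \eqref{eq_ev}.

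By \eqref{eq_hs}, the Rayleigh quotients of $\td{\mathcal H}_s+a$ and $\mathcal H_{s_1}+a$ agree up to a factor $1+O(\delta^{1/2})$. Taking $s_1=s_0$, we conclude that for $s$ near $s_0$ the operator $\mathcal H_s$ has exactly $n$ eigenvalues below $\Lambda$, and none within a fixed distance of $\Lambda$. The same then holds for $\td{\mathcal H}_s$, for every base point $s_1$ near $s_0$. Fix a contour $\Gamma$ that encloses these $n$ eigenvalues and stays at a definite distance from all these spectra.

\emph{Step 2: Expansion of the resolvent.}
By Lemma~\ref{lem_taylor}(b), we may now assume that $S$ is an interval. Conjugate $\td{\mathcal H}_s$ by the square root of the ratio of the volume densities, so that it acts on $L^2(\M_t^{s_1},g)$. Then $\td{\mathcal H}_s=\mathcal H_{s_1}+D_s$, where $D_s$ is a differential operator of order two. By \eqref{eq_ind}, its coefficients have Taylor expansions in $s-s_1$ without constant term, with tempered coefficients, and with remainders that are $\delta^{N+1}$ times a uniformly tempered field.

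Let $\mathcal S$ be the space of smooth functions $u$ on $\M_t^{s_1}$ such that $\rho^{-p}|u|_m$ is bounded for all $p,m$. It lies in the domains of both operators. As an operator on $\mathcal S$, $D_s$ has an expansion to all orders. By Lemma~\ref{lem_decay} and local derivative estimates, the first $n$ orthonormal eigenfunctions $e_1,\dots,e_n$ of $\mathcal H_{s_1}$ lie in $\mathcal S$, and $G=(z-\mathcal H_{s_1})^{-1}$ maps $\mathcal S$ continuously to itself. All bounds are uniform in $s_1$ and $z\in\Gamma$. In the identity
\[ (z-\td{\mathcal H}_s)^{-1}e_i=\sum_{j=0}^N(GD_s)^jGe_i+(z-\td{\mathcal H}_s)^{-1}D_s(GD_s)^NGe_i, \]
the last term is therefore $O(\delta^{N+1})$ in $L^2$, and the other terms have expansions to all orders. Hence the matrices
\[ B^{(l)}_{ij}(s)=\frac1{2\pi\sqrt{-1}}\oint_\Gamma z^l\big\langle(z-\td{\mathcal H}_s)^{-1}e_i,e_j\big\rangle\,dz,\qquad l=0,1, \]
have Taylor expansions at $s_1$ to all orders, with uniform remainders.

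Let $\Pi_s$ be the spectral projection of $\td{\mathcal H}_s$ determined by $\Gamma$. Then $B^{(0)}$ is the Gram matrix of the vectors $\Pi_se_i$. It is close to the identity, so these vectors form a basis of the range of $\Pi_s$. The characteristic polynomial of $\td{\mathcal H}_s$ on this range is thus
\[ \det\big(z-(B^{(0)})^{-1}B^{(1)}\big). \]
By \eqref{eq_ev}, its coefficients differ from those of the polynomial in the theorem by $O(\delta^N)$, for every $N$. So Lemma~\ref{lem_taylor}(a) applies, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_lambda}]
Smoothness follows from Theorem~\ref{thm_spec}. Consider the family of time shifts used in its proof. The field $-2\Ric$ is tempered, solves $Lh=0$ and has the correct initial value, so it equals $h_1$. By Step 2 above, $d\lambda_1/dt$ is the derivative of the Rayleigh quotient of $e^{-f/2}$ in the direction $h_1$.

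The local Harnack inequality and derivative estimates give $|\nabla^mf|\le C_m\rho^{-m}$ for $m\ge1$, and $e^{-f}=O(\rho^p)$ for every $p$. So integration by parts produces no boundary terms, and Perelman's first variation formula \cite[Section~1]{P1} yields
\[ \frac{d\lambda_1}{dt}=2\int\langle\Ric,\Ric+\nabla^2f\rangle e^{-f}\,d\vol. \]
The eigenvalue equation implies that $e^{-f}(\Ric+\nabla^2f)$ is divergence free. Hence we may replace the first $\Ric$ by $\Ric+\nabla^2f$.
\end{proof}

\begin{example}\label{ex}
Consider a reflection symmetric neckpinch on $S^3$ that pinches exactly at the equator at time $t_0$, as in \cite{AK}. For $t<t_0$ the time-slice is connected, so $\lambda_1<\lambda_2$. The slice $\M_{t_0}$ has two isometric components, so $\lambda_1=\lambda_2<\lambda_3$ at $t_0$. By uniqueness, the reflection extends to the singular flow. Each component of a later time-slice descends from just one component of $\M_{t_0}$ \cite[Section~5]{KL}, so none is invariant, and $\lambda_1=\lambda_2$ for $t>t_0$ as well.

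Thus $(\lambda_2-\lambda_1)^2$, which is smooth near $t_0$ by Theorem~\ref{thm_spec}, is positive before $t_0$ and zero afterwards. It is not analytic, and the spectral gap closes faster than any power of $t_0-t$.
\end{example}

\appendix
\section{The Anderson--Chow inequality}
The following inequality is due to Anderson and Chow \cite{AC}. The case of nonnegative curvature is proven in \cite[Section~9]{BK1}. We need it without a sign condition.

\begin{lemma}\label{lem_AC}
For every algebraic curvature tensor in dimension $3$ and every symmetric $2$-tensor $h$, we have $R\,\Rm(h,h)\le|{\Ric}|^2|h|^2$.
\end{lemma}

\begin{proof}
Both sides are unchanged if $\Rm$ changes sign, so we may assume that $R>0$. Diagonalize $h$, and let $x\in\R^3$ be its vector of eigenvalues. Let $A$ be the symmetric matrix with zero diagonal whose other entries are the sectional curvatures $a_1,a_2,a_3$ of the coordinate planes, and let $\mathbf 1=(1,1,1)^T$. Then
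\[ \Rm(h,h)=x^TAx,\qquad R=\mathbf 1^TA\mathbf 1,\qquad|{\Ric}|^2\ge|A\mathbf 1|^2=\tfrac14R^2+\sum a_i^2. \]

If $A$ has only one positive eigenvalue, the reverse Cauchy--Schwarz inequality gives
\[ R\,x^TAx\le(x^TA\mathbf 1)^2\le|A\mathbf 1|^2|x|^2. \]
Otherwise $A$ has two positive eigenvalues. As $\tr A=0$, its largest eigenvalue $\mu$ is then at most the absolute value of the negative one. So $\mu^2\le\frac12\tr A^2=\sum a_i^2$, and $R\mu\le\frac14R^2+\mu^2\le|A\mathbf 1|^2$.
\end{proof}

\end{document}
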